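\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Cosmetic surgeries in arbitrary $3$-manifolds]{Obstructions to purely cosmetic surgeries in arbitrary $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

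\begin{document}

\begin{abstract}
We show that if two distinct Dehn fillings of a compact oriented $3$-manifold with torus boundary are homeomorphic as oriented manifolds, then the manifold is the exterior of a null-homologous knot and the two slopes are also purely cosmetic for the unknot. We deduce that Detcherry's quantum obstruction to purely cosmetic surgeries holds in every closed oriented $3$-manifold. We also prove the oriented knot complement conjecture for all L-spaces.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a compact connected oriented $3$-manifold whose boundary is a torus $T$, and $M(s)$ is its Dehn filling along a slope $s$. Two distinct slopes $s,s'$ form a \emph{purely cosmetic pair} if there is an orientation-preserving homeomorphism from $M(s)$ to $M(s')$. We then write $M(s)\simeq M(s')$. The solid torus has many such pairs: on the exterior of the unknot, $p/q$ and $p/q'$ form one exactly when $q'\equiv q^{\pm1} \pmod p$. Gordon's conjecture \cite{Gor}, which we state in its strong form, says that this is essentially the only example.

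\begin{conjecture}[Cosmetic Surgery Conjecture]\label{conj}
If $\partial M$ is incompressible, then $M$ has no purely cosmetic pair.
\end{conjecture}

Most work on this problem concerns knots in $S^3$. Boyer and Lines \cite{BL} showed that such a knot with a purely cosmetic pair has $\Delta_K''(1)=0$. Ni and Wu \cite{NW15} showed that the slopes are $\pm p/q$ with $q^2\equiv-1\pmod p$, and Hanselman \cite{Han} narrowed them down to $\pm2$ or $\pm1/k$. Detcherry then obtained the following condition on the Jones polynomial $J_K$ from the Witten--Reshetikhin--Turaev invariants.

\begin{theorem}[\cite{Det}]\label{thm:det}
If a non-trivial knot $K\subset S^3$ has a purely cosmetic pair which is not of the form $\{\pm\frac1{5k}\}$, then $J_K(e^{2i\pi/5})=1$.
\end{theorem}

Since then, Daemi, Lidman and Miller Eismeier \cite{DLM} have excluded the slopes $\pm 1/k$, and a recent preprint of OpenAI \cite{OAI} gives a proof of the conjecture for all knots in $S^3$. We use neither result. The open problem now concerns other ambient manifolds, where much less is known.

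To describe what is known there, let $\lambda$ be the \emph{rational longitude} of $M$, the unique slope of finite order in $H_1(M)$. Choose $\mu$ with $\mu\cdot\lambda=1$, and write $p/q$ for the slope $p\mu+q\lambda$. For knots in integral homology spheres, a purely cosmetic pair $\{p/q,p/q'\}$ must have equal Dedekind sums \cite{BL}. A null-homologous knot in a rational homology sphere has at most two integral purely cosmetic pairs \cite{IJT}, and a null-homologous knot in an L-space is determined by its complement \cite{Gai}. The closest result to ours is due to Lee \cite{Lee}. He shows that if $b_1(M)=1$ and $\lambda\neq0$ in $H_1(M)$, then no two slopes \emph{at distance one from $\lambda$} are purely cosmetic. He deduces the oriented knot complement conjecture for manifolds with finite fundamental group.

Our main theorem has no hypothesis on $M$ or on the slopes.

\begin{theorem}\label{thm:slopes}
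Let $\{s,s'\}$ be a purely cosmetic pair for $M$. Then:
\begin{itemize}
\item[(a)] $\lambda=0$ in $H_1(M)$, so that $M$ is the exterior of a null-homologous knot in $M(\mu)$;
\item[(b)] $s=p/q$ and $s'=p/q'$ with $p\geq1$ and $q'\equiv q^{\pm1}\pmod p$.
\end{itemize}
In particular, Conjecture \ref{conj} holds whenever the rational longitude is not null-homologous.
\end{theorem}

Every pair allowed by (b) is realized by the unknot, so (b) is the best restriction on slopes that can hold for all $M$.

Theorem \ref{thm:slopes} lets us carry the quantum obstruction over to every $3$-manifold. Let $Z_r$ be the $\mathrm{SO}_3$ invariant at a prime level $r\geq5$. For a null-homologous knot $K\subset Y$ with its Seifert framing, let
$$v_r(Y,K)=\big(Z_r(Y,K,e_i)\big)_{1\leq i\leq\frac{r-1}2}$$
be the vector of its colored invariants (see Section \ref{sec:tqft}). Let $U$ be the unknot, and let $\Delta(s,s')$ be the distance between two slopes. By Theorem \ref{thm:slopes}(a), the next statement covers all purely cosmetic pairs of distance prime to $r$.

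\begin{theorem}\label{thm:quantum}
Let $K$ be a null-homologous knot in a closed oriented $3$-manifold $Y$, with a purely cosmetic pair $\{s,s'\}$. Let $r\geq5$ be a prime not dividing $\Delta(s,s')$. Then $v_r(Y,K)$ lies in a linear hyperplane which contains $v_r(S^3,U)$ and depends only on $r$, $s$ and $s'$. In particular, if $5\nmid\Delta(s,s')$, then
$$Z_5(Y,K,e_2)=-[2]\,Z_5(Y).$$
\end{theorem}

For $Y=S^3$ the last equation is equivalent to $J_K(e^{2i\pi/5})=1$. Hanselman's pairs have distance $4$ or $2k$, so we recover Theorem \ref{thm:det}.

The proof of Theorem \ref{thm:slopes} also settles the conjecture for L-space fillings.

\begin{theorem}\label{thm:L}
If $\{s,s'\}$ is a purely cosmetic pair for $M$ and $M(s)$ is an L-space, then $\partial M$ is compressible.
\end{theorem}

\begin{corollary}
The oriented knot complement conjecture holds in every L-space $Y$. That is, let $K,K'\subset Y$ be knots whose exteriors have incompressible boundary and are homeomorphic as oriented manifolds. Then an orientation-preserving homeomorphism of $Y$ takes $K$ to $K'$.
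\end{corollary}

\begin{proof}
By Theorem \ref{thm:L}, the homeomorphism between the exteriors matches the meridians. Hence it extends over $Y$.
\end{proof}

This contains the results on knot complements of \cite{Gai} and \cite{Lee} quoted above. It applies, for instance, to the branched double covers of all non-split alternating links \cite{OS05}. The next corollary sharpens the result of \cite{IJT} and extends the obstruction of \cite{BL}.

\begin{corollary}
Let $K$ be a null-homologous knot in a closed oriented $3$-manifold $Y$. The only integral pairs that can be purely cosmetic for $K$ are $\{\pm1\}$ and $\{\pm2\}$. If $b_1(Y)=0$ and $K$ has any purely cosmetic pair, then its symmetrized Alexander polynomial satisfies $\Delta_K''(1)=0$.
\end{corollary}

\begin{proof}
The first claim is Theorem \ref{thm:slopes}(b) with $q=1$ and $q'=-1$. By Walker's surgery formula \cite{Wal}, the Casson--Walker invariants of $Y_{p/q}(K)$ and $Y\# S^3_{p/q}(U)$ differ by a fixed non-zero multiple of $\frac qp\Delta_K''(1)$. The second claim follows, since $S^3_{p/q}(U)\simeq S^3_{p/q'}(U)$.
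\end{proof}

\begin{remark}
We do not prove Conjecture \ref{conj} in full, and we say nothing new about knots in $S^3$. What remains is the case of a null-homologous knot that satisfies the conclusion of Theorem \ref{thm:quantum}, with slopes as in Theorem \ref{thm:slopes}(b) and fillings that are not L-spaces.
\end{remark}

Several ideas in the proofs come from earlier work. Signature invariants were used to compare Dedekind sums in \cite{BL}. Ni and Wu \cite{NW15} played this comparison against an inequality for correction terms. The idea of summing that inequality over spin$^c$ structures to detect the order of $\lambda$ is Lee's \cite{Lee}. The passage from a hyperplane to a line at level $5$ is Detcherry's \cite{Det}.

There are two main new ingredients. First, a homeomorphism $M(s)\to M(s')$ need not preserve the characters that the two fillings have in common. Lemma \ref{lem:orbit} shows that it always preserves enough of them to compare signatures. Second, Proposition \ref{prop:d} bounds the mean correction term for arbitrary adjacent slopes, and its main term is exactly the one in Dedekind's reciprocity law.

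Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:formulas} describes how $\rho$-invariants, correction terms and $Z_r$ vary with the slope. Section \ref{sec:proofs} proves the three theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Slopes and the rational longitude}\label{sec:slopes}
Let $n$ be the order of $\lambda$ in $H_1(M)$, so that $n\lambda$ generates the kernel of $H_1(T)\to H_1(M)$. We write each slope $w\neq\lambda$ as $a\mu+b\lambda$ with $a>0$. Such a slope has infinite order in $H_1(M)$, and the following facts are immediate.
\begin{itemize}
\item[-] The map $H_2(M)\to H_2(M(w))$ is onto, and $b_1(M(w))=b_1(M)-1=b_1(M(\lambda))-1$.
\item[-] The image of $H_1(T)$ in $H_1(M(w))$ is $H_1(T)/\langle w,n\lambda\rangle$. It is cyclic of order $na$ and is generated by the core of the filling.
\item[-] The order of $\Tors H_1(M(w))$ is $a$ times a constant depending only on $M$.
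\end{itemize}
Hence a purely cosmetic pair always has the form $\{p/q,p/q'\}$ with $p\geq1$.

If $n=1$, then $\lambda$ bounds a surface in $M$ which meets $\mu$ algebraically once. In that case $\mu$ generates a direct summand of $H_1(M)$.

We denote by $V$ the solid torus with boundary $T$ and meridian $\lambda$. Thus $V(p/q)=S^3_{p/q}(U)$.

\subsection{Dedekind sums}
For coprime integers $h,k$ with $k\geq1$, let
$$D(h,k)=\frac1{4k}\sum_{i=1}^{k-1}\cot\frac{\pi i}k\cot\frac{\pi ih}k .$$
The following facts can be found in \cite{RG}. The sum $D(h,k)$ is odd in $h$, and is unchanged when $h$ is replaced by its inverse modulo $k$. For $h,k\geq1$ we have the reciprocity law
\begin{equation}\label{eq:recip}
D(h,k)+D(k,h)=-\frac14+\frac{h^2+k^2+1}{12hk}.
\end{equation}
The number $12kD(h,k)$ is an even integer. It is divisible by $3$ if $3\nmid k$, and it satisfies
\begin{equation}\label{eq:cong}
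12hk\,D(h,k)\equiv h^2+1\pmod k.
\end{equation}
If $3\mid k$, this gives $12kD(h,k)\equiv 2h\pmod 3$. Therefore
\begin{equation}\label{eq:six}
12p\,\big(D(q,p)-D(q',p)\big)\in6\Z\qquad\text{unless }3\mid p\text{ and }q\not\equiv q'\pmod 3.
\end{equation}

We also need Franz's independence lemma \cite[\S30]{Coh}. Let $p\geq3$, and let $m_i$, for $i\in(\Z/p)^\times$, be integers with $m_i=m_{-i}$ and $\sum m_i=0$. If $\prod_i(1-\zeta^i)^{m_i}=1$ for every $p$-th root of unity $\zeta\neq1$, then all $m_i$ vanish.

\subsection{The $\rho$-invariants}
Let $Y$ be a closed oriented $3$-manifold and $\chi\colon H_1(Y)\to\QQ/\Z\subset U(1)$ a character. Atiyah, Patodi and Singer \cite{APS} define an invariant $\rho(Y,\chi)$, which is additive under disjoint union and changes sign with the orientation. If $(Y,\chi)$ bounds $(P,\chi)$, then $\rho(Y,\chi)=\sigma(P)-\sigma_\chi(P)$, where $\sigma_\chi$ is the twisted signature. Their formula for lens spaces gives
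\begin{equation}\label{eq:lens}
\sum_\chi\rho(V(p/q),\chi)=\pm4p\,D(q,p),
\end{equation}
where the sum is over all $p$ characters and the sign depends only on conventions.

\subsection{Correction terms}
Floer homology is taken over $\F_2$. An L-space over $\Z$ is also an L-space over $\F_2$. Let $\TT(Y)$ be the set of spin$^c$ structures on $Y$ with torsion first Chern class. It is a torsor over $\Tors H^2(Y)$. For $\ft\in\TT(Y)$, let $d(Y,\ft)\in\QQ$ be the twisted correction term of Behrens and Golla \cite{BG}. It is the correction term of Ozsv\'ath and Szab\'o \cite{OS03} when $b_1(Y)=0$. We write $\bar d(Y)$ for its mean over $\TT(Y)$.

\begin{theorem}[{\cite[Theorem 4.1]{BG}}]\label{thm:BG}
Let $(W,\fu)$ be a negative semidefinite spin$^c$ cobordism from $(Y,\ft)$ to $(Y',\ft')$, with $\ft$ and $\ft'$ torsion. If $H_1(Y;\QQ)\to H_1(W;\QQ)$ is injective, then
$$c_1(\fu)^2+b_2^-(W)\leq4d(Y',\ft')-4d(Y,\ft)+2b_1(Y')-2b_1(Y).$$
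\end{theorem}

A knot $K$ in an L-space $Y$ is \emph{Floer simple} if $\widehat{HFK}(Y,K)$ has rank $|H_1(Y)|$.

\begin{theorem}[\cite{RR}]\label{thm:RR}
If $M$ has two L-space fillings, then its L-space slopes form an interval not containing $\lambda$. For every slope $w$ in the interior of this interval, the core of $M(w)$ is Floer simple.
\end{theorem}

\begin{theorem}[{\cite[Proposition 5.1]{NW14}}]\label{thm:NW}
Let $K$ be a Floer simple knot in an L-space $Y$, with meridian $w$. Let $\Sigma$ be a connected rational Seifert surface for $K$ of minimal genus. Then
$$1-\frac{\chi(\Sigma)}{|\partial\Sigma\cdot w|}=\max_{\ft}\big(d(Y,\ft+\mathrm{PD}[K])-d(Y,\ft)\big).$$
\end{theorem}

\subsection{The $\mathrm{SO}_3$ TQFTs}\label{sec:tqft}
We use the TQFT $Z_r$ of \cite{BHMV} with the conventions of \cite[Section 2]{Det}, for a prime $r\geq5$. The colors are $e_1,\dots,e_{(r-1)/2}$, where $e_1$ is the empty color and $e_2$ is a single strand. The quantum integers are denoted $[i]$. We have $Z_r(Y,K,e_1)=Z_r(Y)$, and
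$$v_r(S^3,U)=Z_r(S^3)\,\big((-1)^{i-1}[i]\big)_i\neq0.$$

The Hermitian space $Z_r(T)$ has an orthonormal basis $(f_i)$, where $f_i$ is the solid torus with meridian $\mu$ whose core is framed by $\lambda$ and colored by $e_i$. The group $\mathrm{SL}_2(\Z)$ acts projectively on $Z_r(T)$, and this action factors through $\mathrm{SL}_2(\F_r)$ \cite{LW}. The Dehn twist along $\mu$ preserves the line $\C f_1$. The rotation exchanging the slopes $\mu$ and $\lambda$ does not, since it sends $f_1$ to a multiple of $\sum_i(-1)^{i-1}[i]f_i$.

\section{Surgery formulas}\label{sec:formulas}

\subsection{Sums of $\rho$-invariants}

\begin{proposition}\label{prop:rho}
Let $s=p/q$ and $s'=p/q'$ be distinct slopes. Let $S$ be a finite group of characters of $H_1(M)$ which vanish on $s$ and $\lambda$, and hence on $s'$. Suppose that some element of $S$ restricts to a character of order $p$ on $H_1(T)$, and that
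$$\sum_{\chi\in S}\rho(M(s),\chi)=\sum_{\chi\in S}\rho(M(s'),\chi).$$
Then $12p\,|D(q,p)-D(q',p)|<6$.
\end{proposition}

\begin{proof}
Let $N$ and $N'$ be the solid tori filling $s$ and $s'$. Take the product of $T$ with a hexagon, and glue $M\times I$, $N\times I$ and $N'\times I$ to three alternate sides. This gives a $4$-manifold $P_M$ with boundary $-M(s)\sqcup M(s')\sqcup L$, where $L=N\cup N'$. Define $P_V$ in the same way, with $V$ in place of $M$. By Wall's theorem \cite{Wall}, both have the same signature, namely the Maslov index of $\lambda,s,s'$ up to sign.

Each $\chi\in S$ extends over $P_M$. Since $\chi(\lambda)=0$, its restriction to $T$ extends over $P_V$, and we denote this extension by $\chi$ too. The two characters agree on $L$. Subtracting the signature formulas for $P_M$ and $P_V$, we find that
$$\delta(\chi):=\big(\rho(M(s'),\chi)-\rho(M(s),\chi)\big)-\big(\rho(V(s'),\chi)-\rho(V(s),\chi)\big)$$
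is equal to $\sigma_\chi(P_V)-\sigma_\chi(P_M)$. In particular $\delta(0)=0$.

The twisted intersection form of $P_M$ vanishes on the image of $H_2(M(s);\C_\chi)$. So its rank is at most the dimension of
$$H_2(P_M,M(s);\C_\chi)\cong H_2(N',T;\C_\chi).$$
This dimension is $1$ if $\chi|_T=0$, and $0$ otherwise. The same holds for $P_V$. Thus $|\delta(\chi)|\leq2$ on the subgroup $S_0=\{\chi\in S:\chi|_T=0\}$, and $\delta(\chi)=0$ outside $S_0$.

Each of the $p$ characters of $H_1(T)/\langle s,\lambda\rangle=H_1(V(s))=H_1(V(s'))$ is the restriction of exactly $|S_0|$ elements of $S$. Summing $\delta$ over $S$ and using \eqref{eq:lens} gives
$$4p\,|S_0|\,|D(q,p)-D(q',p)|\leq2(|S_0|-1).\qedhere$$
\end{proof}

\subsection{Mean correction terms}\label{sec:W}
Let $w=a/b$ and $w'=a'/b'$ be slopes with $a,a'>0$ and $e=ab'-a'b=\pm1$. Set $Y=M(w)$ and $Y'=M(w')$. Let $W$ be the cobordism from $Y$ to $Y'$ given by a $2$-handle attached along the core of $Y$ with framing $w'$. It contains $M\times I$. Turned upside down, it is a $2$-handle attached along the core of $Y'$.

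By Section \ref{sec:slopes}, the groups $H_2(Y)$, $H_2(Y')$ and $H_2(M)$ have the same image $R$ in $H_2(W)$, and $H_2(W)=R\oplus\Z v$ for some class $v$. This class maps to $\pm na$ times a generator of $H_2(W,Y)$, and to $\pm na'$ times a generator of $H_2(W,Y')$. Since $aw'-a'w=e\lambda$, the rational self-linking number of the framed core of $Y$ is $\pm a'/a$. Hence $v\cdot v=\pm n^2aa'$, and the sign is determined by $e$. We call $(w,w')$ \emph{negative} if $v\cdot v<0$. Exactly one of $(w,w')$ and $(w',w)$ is negative.

\begin{proposition}\label{prop:d}
If $(w,w')$ is negative, then
\begin{equation}\label{eq:step}
\bar d(Y')-\bar d(Y)\ \geq\ -D(a,a')-D(a',a)+\frac{1-n^{-2}}{12aa'} .
\end{equation}
\end{proposition}

\begin{proof}
Let $\UU$ be the set of spin$^c$ structures on $W$ whose first Chern class vanishes on $R$. These are exactly the structures that are torsion on one end, or equivalently on both. For $\fu\in\UU$ put $k(\fu)=\langle c_1(\fu),v\rangle$. Theorem \ref{thm:BG} reads
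\begin{equation}\label{eq:one}
d(Y',\fu|_{Y'})-d(Y,\fu|_Y)\ \geq\ \frac14\Big(1-\frac{k(\fu)^2}{n^2aa'}\Big).
\end{equation}
The values of $k$ are the integers congruent to $n^2aa'$ modulo $2$, which we call \emph{admissible}. Each level set of $k$ is a single orbit of $\Tors H^2(W)$.

Let $\gamma,\gamma'\in H^2(W)$ be the images of generators of $H^2(W,Y)$ and $H^2(W,Y')$, with signs chosen so that $\langle\gamma,v\rangle=na$ and $\langle\gamma',v\rangle=na'$. The restriction $\UU\to\TT(Y)$ is onto, and its fibers are the orbits of $\gamma$. Adding $\gamma$ raises $k$ by $2na$. So we have:
\begin{itemize}
\item[$(*)$] for any set of $na$ consecutive admissible values, the structures with $k$ in that set restrict bijectively onto $\TT(Y)$; the same holds for $Y'$ with $na'$ in place of $na$.
\end{itemize}

Take three independent random variables:
\begin{itemize}
\item[-] $\xi$, uniform on $\{1-na,3-na,\dots,na-1\}$;
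\item[-] $\xi'$, uniform on $\{1-na',3-na',\dots,na'-1\}$;
\item[-] $\varepsilon$, uniform on $\{\pm1\}$ if $n$ is odd, and equal to $0$ if $n$ is even.
\end{itemize}
Since $a$ and $a'$ are coprime, $a+a'+aa'$ is odd, and so $k=\xi+\xi'+\varepsilon$ is admissible. Given $k$, choose $\fu$ uniformly in the corresponding level set.

Condition on $\xi'$ and $\varepsilon$. Then $(*)$ shows that $\fu|_Y$ is uniform on $\TT(Y)$. In the same way, $\fu|_{Y'}$ is uniform on $\TT(Y')$. Moreover
$$\mathbb E(k^2)=\frac{n^2a^2-1}3+\frac{n^2a'^2-1}3+\mathbb E(\varepsilon^2)\leq\frac{n^2(a^2+a'^2)+1}3 .$$
Taking expectations in \eqref{eq:one} gives
$$\bar d(Y')-\bar d(Y)\geq\frac14-\frac{a^2+a'^2+n^{-2}}{12aa'},$$
which is \eqref{eq:step} by \eqref{eq:recip}.
\end{proof}

We now examine the case of equality. Let $z_w\in H^2(M(w))$ be the Poincar\'e dual of the core. It generates the kernel of the surjection $H^2(M(w))\to H^2(M)$. So the restriction $\TT(M(w))\to\TT(M)$ is onto, and its fibers are the orbits of $z_w$. Let $c_w\colon\TT(M)\to\QQ$ be the mean of $d(M(w),\cdot)$ over these fibers.

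\begin{proposition}\label{prop:equality}
Suppose that $(w,w')$ is negative, that $n=1$, and that \eqref{eq:step} is an equality.
\begin{itemize}
\item[(i)] For a suitable orientation of the core of $Y$, there are a map $\ell\colon\TT(Y)\to\{0,\dots,a-1\}$ and a homomorphism $\psi\colon\Tors H^2(Y)\to\Z/a$ such that, for all $\ft$ and $x$,
$$d(Y,\ft+z_w)-d(Y,\ft)=\frac{2\ell(\ft)+1-a}a,\qquad \ell(\ft+x)\equiv\ell(\ft)+\psi(x)\pmod a,$$
and $b\,\psi(z_w)\equiv\pm1\pmod a$. The same holds for $Y'$, with $w',a',b'$ in place of $w,a,b$.
\item[(ii)] The function $c_{w'}-c_w$ is constant.
\end{itemize}
\end{proposition}

\begin{proof}
Inequality \eqref{eq:one} must be an equality for every $\fu$ of positive probability, that is, whenever $|k(\fu)|\leq a+a'-1$.

(i) Orient the core so that $\gamma'|_Y=z_w$. The integers $k$ with $|k+a'|\leq a-1$ and $k+a'\equiv a-1\pmod 2$ are $a$ consecutive admissible values. By $(*)$, each $\ft\in\TT(Y)$ has a unique extension $\fu$ with $k=k(\fu)$ among them. Define $\ell(\ft)$ by $k+a'=2\ell(\ft)+1-a$.

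The structure $\fu+\gamma'$ restricts to $\ft+z_w$ on $Y$, agrees with $\fu$ on $Y'$, and has $k(\fu+\gamma')=k+2a'$. Both $|k|$ and $|k+2a'|$ are at most $a+a'-1$. Subtracting the two equalities \eqref{eq:one} gives
$$d(Y,\ft+z_w)-d(Y,\ft)=\frac{(k+2a')^2-k^2}{4aa'}=\frac{k+a'}a .$$
For $x\in\Tors H^2(Y)$, choose an extension $\tilde x\in H^2(W)$ and set $\psi(x)=\langle\tilde x,v\rangle \bmod a$. This is well defined, because $\tilde x$ is unique up to multiples of $\gamma$. Adding $\tilde x$ changes $k$ by $2\langle\tilde x,v\rangle$, which gives the congruence for $\ell$. Finally $\psi(z_w)=a'$, and $a'b\equiv\pm1\pmod a$.

For $Y'$, exchange the roles of the two ends. The difference of correction terms becomes $-(k+a)/a'$, and we define $\ell$ and $\psi$ with the corresponding change of sign.

(ii) Since $n=1$, the class $\mu$ generates a summand of $H_1(M)$, and $H_1(W)=H_1(M)/\langle\mu\rangle$. So $H_1(M)\to H_1(W)$ is an isomorphism on torsion, and therefore so is $H^2(W)\to H^2(M)$. Each level set of $k$ thus restricts bijectively onto $\TT(M)$. It follows that the random variables $k$ and $\fu|_M$ are independent.

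Now take the expectation of the equality \eqref{eq:one} conditional on $\fu|_M=\mathfrak m$. The left side gives $c_{w'}(\mathfrak m)-c_w(\mathfrak m)$, and the right side does not depend on $\mathfrak m$.
\end{proof}

\subsection{The invariants $Z_r$}

\begin{proposition}\label{prop:Z}
For each slope $s$ there is a vector $u_s\in Z_r(T)\cong\C^{(r-1)/2}$ such that
$$Z_r(Y_s(K))=\langle\langle v_r(Y,K),u_s\rangle\rangle$$
for every null-homologous knot $K$ in every closed oriented $3$-manifold $Y$. If $r\nmid\Delta(s,s')$, then $u_s\neq u_{s'}$.
\end{proposition}

\begin{proof}
The formula is proved as in \cite[Proposition 3.1]{Det}. The vector of the exterior $M$ has coordinates $v_r(Y,K)$ in the basis $(f_i)$. The filling solid torus gives the image of $f_1$ under a mapping class taking $\mu$ to $s$. The gluing axiom pairs these two vectors, up to a phase determined by the Maslov index of $\mu$, $s$ and the kernel of $H_1(T;\QQ)\to H_1(M;\QQ)$. This kernel is $\QQ\lambda$ for all $(Y,K)$, so the phase can be absorbed into $u_s$.

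The line $\C u_s$ is preserved by the Dehn twist along $s$. If $r\nmid\Delta(s,s')$, then $s$ and $s'$ form a basis of $H_1(T;\F_r)$, so the twists along them generate $\mathrm{SL}_2(\F_r)$. If $u_s=u_{s'}$, the line $\C u_s$ would be invariant under the whole group. So would its translate $\C f_1$, contrary to Section \ref{sec:tqft}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

Fix a purely cosmetic pair $s=p/q$, $s'=p/q'$ and an orientation-preserving diffeomorphism $h\colon M(s)\to M(s')$. Write $s'=s+j\lambda$, and put $g=\gcd(n,j)$ and $m=n/g$. Then $m$ is the order of $j\lambda$ in $B=H_1(M)$.

\subsection{Characters preserved by the homeomorphism}
Let $X$ and $X'$ be the subgroups of $\Hom(B,\QQ/\Z)$ consisting of the characters that vanish on $s$ and on $s'$, respectively. They are the character groups of the two fillings, so $h$ induces an isomorphism $F=h^*\colon X'\to X$. Let $E$ be the set of $\chi\in X\cap X'$ whose iterates $F(\chi),F^2(\chi),\dots$ are all defined and lie in $X\cap X'$. It is a subgroup, and $F(E)\subset E$.

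Choose a homomorphism $\varphi\colon B\to\QQ$ with $\varphi(s)=1$. Then $\varphi(\lambda)=0$, $\varphi(s')=1$ and $\varphi(\mu)=1/p$. Let $\kappa\in X\cap X'$ be the reduction of $\varphi$ modulo $\Z$. For $\chi\in X$, the value $\chi(s')=\chi(j\lambda)$ is killed by $m$. Hence
\begin{equation}\label{eq:correct}
\text{for each }\chi\in X\text{ there is }\tau\in\tfrac1m\Z\text{ such that }\chi+\tau\varphi\in X',
\end{equation}
where $\tau\varphi$ is read modulo $\Z$.

\begin{lemma}\label{lem:orbit}
We have $\kappa\in E$ and $mX\subset E$.
\end{lemma}

\begin{proof}
Define $\chi_i\in X$ and $\tau_i\in\frac1m\Z$ recursively. Start with $\chi_0=0$ and $\tau_0=1$, and put $\chi_{i+1}=F(\chi_i+\tau_i\varphi)$. For $i\geq1$, choose $\tau_i$ by \eqref{eq:correct} applied to $\chi_i$, taking $\tau_i=0$ whenever $\chi_i\in X'$. Suppose that all $\tau_i$ are integers. Then all $\chi_i$ lie in $X'$, so $\chi_i=F^i(\kappa)$ for $i\geq1$, and $\kappa\in E$. It therefore suffices to prove that the $\tau_i$ are integers.

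Define $b_i\in B$ by taking $b_0=s'$ and letting $b_{i+1}$ be any lift of $h_*(b_i \bmod s)\in B/\langle s'\rangle$. Put $y_i=\varphi(b_i)$, so that $y_0=1$. For all $i,l\geq0$, the definition of $F$ gives
$$\chi_{l+1}(b_i)=\chi_l(b_{i+1})+\tau_ly_{i+1}\quad\text{in }\QQ/\Z.$$
For $N\geq0$ we have $\chi_N(b_0)+\tau_Ny_0=0$, because $\chi_N+\tau_N\varphi\in X'$. Applying the displayed identity $N$ times and using $\chi_0=0$, we obtain $\sum_{i=0}^N\tau_{N-i}y_i\in\Z$.

In other words, the power series $\tau(t)=\sum\tau_it^i$ and $y(t)=\sum y_it^i$ have their product in $\Z[[t]]$. Both have constant term $1$. Both have bounded denominators, since $B$ is finitely generated.

We conclude as in Gauss's lemma. For a prime $\pi$, let $\alpha,\beta\geq0$ be minimal such that $\pi^\alpha\tau(t)$ and $\pi^\beta y(t)$ have $\pi$-integral coefficients. Their reductions in the domain $\F_\pi[[t]]$ are non-zero, and hence so is the reduction of $\pi^{\alpha+\beta}\tau(t)y(t)$. This forces $\alpha=\beta=0$. So $\tau(t)\in\Z[[t]]$, and $\kappa\in E$.

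Now let $\chi\in X$, and let $\chi'=\chi+\tau\varphi\in X'$ be as in \eqref{eq:correct}. Since $m\tau\in\Z$, we have $m\chi=m\chi'-(m\tau)\kappa\in X\cap X'$, and
$$F(m\chi)=mF(\chi')-(m\tau)F(\kappa)\in mX+E.$$
Thus $mX+E$ is contained in $X\cap X'$ and is mapped to itself by $F$. So it is contained in $E$.
\end{proof}

The core of $M(s)$ has order $np$, so there is $\chi_*\in X$ whose restriction to $H_1(T)$ has order $np$. Let $S_1\subset E$ be the subgroup generated by the forward $F$-orbits of $\kappa$ and $m\chi_*$. It has finite exponent and $B$ is finitely generated, so it is finite. As $F$ is injective, $F(S_1)=S_1$. Every element of $S_1$ vanishes on $j\lambda$ and on $n\lambda$, and hence on $g\lambda$.

\subsection{The Dedekind sums agree}

\begin{lemma}\label{lem:three}
If $3\mid p$, then $q\equiv q'\pmod 3$.
\end{lemma}

\begin{proof}
Suppose that $3\mid p$ and $3\nmid j$. Let $3^\nu$ be the largest power of $3$ dividing $p$. Let $G$ be the $3$-primary part of $S_1$, and let $G_0$ be the subgroup of elements of $G$ that vanish on $H_1(T)$. Then $F(G)=G$.

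Since $3\nmid j$, the elements of $G$ vanish on $\lambda$. Their values on $\mu$ are therefore killed by $3^\nu$. Let $c$ be the prime-to-$3$ part of the order of $\kappa$. Then $c\kappa\in G$, and $c\kappa(\mu)=c/p$ has order $3^\nu$. So every $\chi\in G$ can be written uniquely as
$$\chi=\chi_0+tc\kappa,\qquad\chi_0\in G_0,\quad 0\leq t<3^\nu.$$

Consider the symmetric linking pairing $\langle\chi_1,\chi_2\rangle=(\chi_1\cup\beta\chi_2)[M(s)]\in\QQ/\Z$ on $X$, where $\beta$ is the Bockstein. Let $\langle\cdot,\cdot\rangle'$ be the same pairing on $X'$. The map $F$ is an isometry between them. The two pairings agree on $G_0$, because elements of $G_0$ are pulled back from $M/T$, to which both fillings map with degree one.

Choose $\theta,\theta'\in H_1(T)$ with $s\cdot\theta=s'\cdot\theta'=1$. These classes represent the two cores. Since $\varphi(s)=1$, the class $\beta\kappa\in H^2(M(s))$ is Poincar\'e dual to the core, up to a sign $\epsilon$ that depends only on conventions. The same is true in $M(s')$. Thus $\langle\chi,\kappa\rangle=\epsilon\chi(\theta)$ and $\langle\chi,\kappa\rangle'=\epsilon\chi(\theta')$.

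Let $x$ and $x'$ be the coefficients of $\mu$ in $\theta$ and $\theta'$. Then $qx\equiv q'x'\equiv-1\pmod p$, and
$$\langle\chi,\chi\rangle=\langle\chi_0,\chi_0\rangle+\epsilon t^2c^2\frac xp,\qquad\langle\chi,\chi\rangle'=\langle\chi_0,\chi_0\rangle+\epsilon t^2c^2\frac{x'}p .$$
Put $\mathbf e(y)=\exp(2i\pi\,3^{\nu-1}y)$. Since $F(G)=G$, the sums of $\mathbf e(\langle\chi,\chi\rangle)$ and of $\mathbf e(\langle\chi,\chi\rangle')$ over $G$ are equal. Both factor, with common factor $\sum_{\chi_0\in G_0}\mathbf e(\langle\chi_0,\chi_0\rangle)$. This factor is non-zero: for a symmetric pairing on a group of odd order, the squared modulus of the Gauss sum is the order of the group times the order of the radical.

Cancelling this factor, and writing $u=\epsilon3^\nu c^2/p$, which is an integer prime to $3$, we get
$$\sum_{t=0}^{3^\nu-1}e^{2i\pi uxt^2/3}=\sum_{t=0}^{3^\nu-1}e^{2i\pi ux't^2/3}.$$
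The two sides are $3^{\nu-1}i\sqrt3$ times the Legendre symbols $\left(\frac{ux}3\right)$ and $\left(\frac{ux'}3\right)$. Hence $x\equiv x'\pmod 3$. This gives $3\mid j$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:dedekind}
We have $D(q,p)=D(q',p)$.
\end{proposition}

\begin{proof}
Let $S=gS_1$. Its elements vanish on $s$ and $\lambda$. It contains $gm\chi_*=n\chi_*$, whose restriction to $H_1(T)$ has order $p$. We have $F(S)=S$ and $\rho(M(s'),\chi)=\rho(M(s),F\chi)$, so the two sums in Proposition \ref{prop:rho} are equal. Hence $12p\,(D(q,p)-D(q',p))$ has absolute value less than $6$. By \eqref{eq:six} and Lemma \ref{lem:three}, it is a multiple of $6$.
\end{proof}

\subsection{The longitude and the slopes}

\begin{proof}[Proof of Theorem \ref{thm:slopes}(a)]
List the reduced fractions $b_i/a_i$ with $1\leq a_i\leq2p$ between $q/p$ and $q'/p$, in monotone order. They give slopes $w_i=a_i\mu+b_i\lambda$, for $0\leq i\leq N$, with $w_0=s$, $w_N=s'$ and $N\geq2$. These fractions are consecutive terms of a Farey sequence, so $e=a_ib_{i+1}-a_{i+1}b_i$ equals $\pm1$ and does not depend on $i$. After exchanging $s$ and $s'$ if necessary, all the pairs $(w_i,w_{i+1})$ are negative.

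We have $a_ib_{i+1}\equiv e\pmod{a_{i+1}}$ and $a_{i+1}b_i\equiv-e\pmod{a_i}$. Therefore
$$D(a_i,a_{i+1})+D(a_{i+1},a_i)=e\,\big(D(b_{i+1},a_{i+1})-D(b_i,a_i)\big).$$
Sum \eqref{eq:step} along the chain. The Dedekind sums telescope, and they cancel by Proposition \ref{prop:dedekind}. We are left with
\begin{equation}\label{eq:total}
0=\bar d(M(s'))-\bar d(M(s))\ \geq\ \frac{1-n^{-2}}{12}\sum_{i=0}^{N-1}\frac1{a_ia_{i+1}} .
\end{equation}
Hence $n=1$.
\end{proof}

Since $n=1$, inequality \eqref{eq:total} is an equality. So \eqref{eq:step} is an equality at every step, and Proposition \ref{prop:equality} applies along the whole chain. In particular $c_{s'}-c_s$ is constant. Its mean is $\bar d(M(s'))-\bar d(M(s))=0$, so
\begin{equation}\label{eq:c}
c_s=c_{s'}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:slopes}(b)]
We may assume that $p\geq3$. We adapt the classification of lens spaces by torsion, using the Fourier transform of $d$ in place of the torsion.

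Let $Y$ be a closed oriented $3$-manifold, let $A=\Tors H^2(Y)$, and let $\omega\colon A\to\C^*$ be a character. Set
$$\Phi_Y(\omega)=\Big|\frac1{|A|}\sum_{x\in A}\omega(x)\,d(Y,\ft_0+x)\Big|.$$
This does not depend on $\ft_0\in\TT(Y)$. Let $\mathcal M(Y)$ be the multiset of sequences
$$\big(\Phi_Y(\omega),\Phi_Y(\omega^2),\dots,\Phi_Y(\omega^{p-1})\big),$$
where $\omega$ runs over the characters of order $p$ with $\Phi_Y(\omega)\neq0$. It is an invariant of the oriented manifold $Y$. We compute it for $Y=M(s)$, writing $z=z_s$.

The characters with $\omega(z)=1$ are the characters of $\Tors H^2(M)$. For these, $\Phi_Y(\omega)$ is the modulus of the corresponding Fourier coefficient of $c_s$. By \eqref{eq:c}, they contribute the same sequences to $\mathcal M(M(s))$ and to $\mathcal M(M(s'))$.

Suppose now that $\zeta=\omega(z)\neq1$. By Proposition \ref{prop:equality}(i),
$$|1-\zeta|\,\Phi_Y(\omega)=\frac2p\,\Big|\frac1{|A|}\sum_{x\in A}\omega(x)\,\ell(\ft_0+x)\Big|.$$
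The number $\ell(\ft_0+x)$ depends only on $\psi(x)$, so the right side vanishes unless $\omega$ factors through $\psi$. If it does, then $\zeta^p=1$, and $\omega(x)=\zeta^{\pm q\psi(x)}$ because $q\psi(z)\equiv\pm1\pmod p$. The map $\psi$ is onto $\Z/p$, and $\sum_{l=0}^{p-1}l\eta^l=p/(\eta-1)$ for every $p$-th root of unity $\eta\neq1$. Hence
$$\Phi_Y(\omega)=\frac2{p\,|1-\zeta|\,|1-\zeta^q|}.$$
So the remaining part of $\mathcal M(M(s))$ consists of the sequences
$$\Big(\frac2{p\,|1-\zeta^i|\,|1-\zeta^{iq}|}\Big)_{1\leq i<p},$$
one for each primitive $p$-th root of unity $\zeta$. The same holds for $M(s')$, with $q'$ in place of $q$.

Since $\mathcal M(M(s))=\mathcal M(M(s'))$, these remaining parts coincide. So there is $u\in(\Z/p)^\times$ such that
$$|1-\zeta|\,|1-\zeta^q|=|1-\zeta^u|\,|1-\zeta^{uq'}|$$
for all $p$-th roots of unity $\zeta\neq1$. Squaring and applying Franz's lemma gives $\{\pm1,\pm q\}=\{\pm u,\pm uq'\}$ as multisets. Thus $q'\equiv\pm q^{\pm1}\pmod p$.

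It remains to treat the case $q'\equiv-q^{\pm1}$. Then $D(q',p)=-D(q,p)$, so $D(q,p)=0$ by Proposition \ref{prop:dedekind}. By \eqref{eq:cong} we have $q^2\equiv-1\pmod p$, and therefore $q'\equiv-q^{\pm1}\equiv q^{\mp1}$.
\end{proof}

\subsection{The quantum obstruction and L-spaces}

\begin{proof}[Proof of Theorem \ref{thm:quantum}]
By Proposition \ref{prop:Z}, the orthogonal complement of $u_s-u_{s'}$ is a hyperplane, and it depends only on $r$, $s$ and $s'$. It contains $v_r(Y,K)$, because $Y_s(K)\simeq Y_{s'}(K)$. It contains $v_r(S^3,U)$, because $S^3_s(U)\simeq S^3_{s'}(U)$ by Theorem \ref{thm:slopes}(b).

For $r=5$ the ambient space has dimension $2$, so this hyperplane is the line spanned by $(1,-[2])$. The first coordinate of $v_5(Y,K)$ is $Z_5(Y)$, so the second is $-[2]Z_5(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}]
Oriented prime decompositions are unique, and connected summands of L-spaces are L-spaces. We may therefore discard the closed summands of $M$ and assume that it is irreducible.

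Both $s$ and $s'$ are L-space slopes. The slope $w_1$ of the chain above lies strictly between them, in the arc that avoids $\lambda$. By Theorem \ref{thm:RR}, the manifold $Y=M(w_1)$ is an L-space and its core is Floer simple. By Proposition \ref{prop:equality}(i),
$$d(Y,\ft+z_{w_1})-d(Y,\ft)\leq1-\frac1{a_1}<1\qquad\text{for all }\ft.$$
Theorem \ref{thm:NW} now shows that a minimal genus rational Seifert surface for the core has positive Euler characteristic. It is therefore a disk in $M$ with boundary $\lambda$.
\end{proof}

\end{document}
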